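# Global energy-conserving weak solutions for axisymmetric vortex sheets

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the three-dimensional Euler equations have a global axisymmetric swirl-free weak solution for every finite-energy axisymmetric vortex sheet, with no sign condition. The solution conserves energy, except possibly at one instant, and its vorticity remains a measure. The proof uses the viscosity-independent bound on $\omega^\theta/r$ to construct a compact convex set of generalized solutions. Restarting the vanishing viscosity limit inside this set produces a quantitative energy gap, which we then fill by convex integration.

## 1. Introduction

Let $\mathbb H=\{y=(r,z):r>0\}$. A field on $\mathbb R^3$ is *equivariant* if it commutes with the action of $O(2)$ on $(x_1,x_2)$. For vector fields this means axisymmetric without swirl. Let $\mathcal H$ be the space of equivariant divergence-free $L^2$ fields. The vorticity of $u\in\mathcal H$ is the distribution $\omega=\partial_zu_r-\partial_ru_z$ on $\mathbb H$.

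A *vortex-sheet datum* is a field $u_0\in\mathcal H$ whose vorticity $\omega_0$ is a finite signed measure on $\mathbb H$.

Let $\mathcal V$ consist of all divergence-free fields in $C_c^\infty(\mathbb R^3)$. They need not be symmetric, and their supports may meet the axis. A *global weak solution* is a bounded, weakly continuous map $u:[0,\infty)\to\mathcal H$ with $u(0)=u_0$ and
$$\langle u(t)-u(s),\varphi\rangle=\int_s^t\!\!\int u\otimes u:\nabla\varphi\qquad(\varphi\in\mathcal V,\ s<t).$$

### Previous results

Delort [7] proved global existence for planar vortex sheets of one sign. He then showed in [8] that this argument fails in axial symmetry: the usual approximations either converge strongly, or converge to a field that is not a solution. Existence for axisymmetric sheets has remained open, even for one sign; see [11, 12]. The closest results are these.

- **Axisymmetric existence.** Global weak solutions exist for $\omega_0/r\in L(\log L)^\alpha$ with $\alpha>1/2$ (Chae–Imanuvilov [5]), and for $\omega_0/r\in L^1\cap L^p$ with $p>1$ (Jiu–Wu–Yang [11]).
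- **Energy conservation.** Bae–Chen–Kim [2], improving Nobili–Seis [16], obtain energy-conserving solutions for $\omega_0/r\in L^1\cap L^p$ with $p\ge4/3$. They reach $p>1$ under additional moment and one-sided integrability conditions.
- **Planar sheets of arbitrary sign.** Li [15], building on Bruè–Colombo–Kumar [3], constructs global solutions with bounded vorticity mass. That theorem asserts no energy inequality.
- **Admissible solutions.** On the torus, every $L^2$ datum has a weak solution whose energy never exceeds its initial value [18]. That theorem gives no vorticity bound and no axial symmetry.

### New results

Let $u^{\nu,\delta}$ be the global smooth Navier–Stokes solution with viscosity $\nu$ and datum $e^{\delta\Delta}u_0$.

**Theorem 1.** For every vortex-sheet datum there are $T_*\in[0,\infty]$ and a global weak solution $u$ with the following properties.

(a) $\|u(t)\|_{L^2}\le\|u_0\|_{L^2}$ for all $t$, with equality for all $t\ne T_*$.

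(b) For every $t$ we have $\omega(t)=\bar\omega(t)+\tilde\omega(t)$, where $\bar\omega(t)$ is a measure, $\tilde\omega(t)$ is a function, and
$$\bar\omega^\pm(t)(\mathbb H)\le\omega_0^\pm(\mathbb H),\qquad \int_{\mathbb H}r^{1/2}|\tilde\omega(t)|\,dy\le C\|u_0\|_{L^2}.$$
The constant $C$ is absolute, and the last integral tends to $0$ as $t\to0$.

(c) For every $T<T_*$, $u^{\nu,\delta}\to u$ in $C([0,T];L^2)$ as $(\nu,\delta)\to0$.

If $T_*<\infty$, there are infinitely many such solutions.

The axis has zero $H^1$ capacity, so it contributes nothing to the curl of an $L^2$ field. Thus (b) shows that $\operatorname{curl}u(t)$ is a Radon measure on $\mathbb R^3$, with mass bounded uniformly in time on each infinite cylinder $\{r<\rho\}$. If $\omega_0\ge0$, the singular part of $\omega(t)$ stays nonnegative.

For compactly supported vorticity, the weight $r^{1/2}$ can be removed at the price of an arbitrarily small energy error.

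**Theorem 2.** Suppose also that $\omega_0$ has compact support in $\mathbb H$, and let $\eta>0$. There is a global weak solution $u\in C([0,\infty);L^2)$ such that, for all $t>0$, $\omega(t)\in L^1(\mathbb H)$ and
$$\int_{\mathbb H}\omega^\pm(t)\,dy\le\omega_0^\pm(\mathbb H)+\eta,\qquad \big|\|u(t)\|_{L^2}-\|u_0\|_{L^2}\big|\le\eta .$$

Energy conservation together with a vorticity bound is new in the plane as well.

**Theorem 3.** Let $u_0\in L^2(\mathbb R^2)$ be divergence free, with vorticity a finite signed measure. Then Theorem 1 holds for the planar Euler equations, with $\mathbb R^2$ in place of $\mathbb H$ and no weight in (b).

We do not determine $T_*$. After $T_*$, and in Theorem 2, we do not claim that the solutions are vanishing viscosity limits or that they preserve the sign of the vorticity exactly.

### Method and credit

The starting point is the method of Abe [1]: $\omega/r$ solves a drift–diffusion equation whose $L^q$ bounds are independent of viscosity and survive the inviscid limit. We use it at the endpoint $q=1$, where the limit is not known to solve Euler. The bound is, however, convex and stable under restarting. Section 4 exploits these two properties.

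Our generalized solutions are a variant of Lasarzik's energy-variational solutions [14]. Restarting to discard a defect is familiar from the work of Breit, Feireisl and Hofmanová on dissipative solutions. In view of [18], we claim no priority for the qualitative existence of an energy gap. The vorticity bound requires the quantitative form (12).

Section 3 follows the idea of [3] that only a bounded number of moving vortices should be present at any time. We implement it with jets and temporal correctors in the spirit of [4, 6]. Axial symmetry adds an obstruction: a multiple of the meridional identity matrix is not a pressure, so stresses cannot be made positive in the usual way. Lemma 4 resolves this.

## 2. Stresses

Integrals over $\mathbb R^3$, including $\langle\cdot,\cdot\rangle$, use the measure $dx/2\pi$. This is $r\,dy$ for invariant integrands. For a symmetric matrix, $|F|$ is the sum of the absolute values of its eigenvalues. We write $\nabla^s$ for the symmetric gradient and use the operator norm in $\|\nabla^s\varphi\|_\infty$.

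Fix the weight $\varpi=1$ (for Theorem 1) or $\varpi=1+1/r$ (for Theorem 2). Both are Muckenhoupt $A_1$ weights on $\mathbb R^3$, so the Leray projection $\mathbb P$ is bounded on $L^2(\varpi)$. Set
$$\|u\|^2=\int|u|^2\varpi,\qquad\|F\|_1=\int|F|\varpi,\qquad N(u)=\int_{\mathbb H}(r\varpi)^{1/2}|\operatorname{curl}u|\,dy,$$
and let $\mathcal H_\varpi=\{u\in\mathcal H:\|u\|<\infty\}$.

Let $\mathcal X$ be the space of equivariant symmetric matrix fields with $\|F\|_1<\infty$. Each is the sum of a $2\times2$ block in the $(r,z)$ directions and a term $F_\theta\,e_\theta\otimes e_\theta$. We call $F$ *meridional* if $F_\theta=0$. In that case
$$\operatorname{div}F=r^{-1}\operatorname{div}_y(rF).$$

A matrix field or measure $F$ is *null* if $\int F:\nabla\varphi=0$ for all $\varphi\in\mathcal V$. For equivariant $F$ it suffices, by averaging, to test equivariant $\varphi$. We write $F\sim F'$ if $F-F'$ is null.

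Let $\mathcal Y$ be the quotient of $\mathcal X$ by the closed subspace of null fields, with norm $[\,\cdot\,]$. Let $\mathcal P\subset\mathcal X$ be the cone of positive semidefinite meridional fields. The norm $\|\cdot\|_1$ is additive on $\mathcal P$. Define
$$\mathcal K_a=\text{the closure in }\mathcal Y\text{ of }\{S\in\mathcal P:\|S\|_1=a\}.$$

**Lemma 4.** There is $C_0\ge1$ such that every $F\in\mathcal X$ is equivalent to some $S\in\mathcal P$ with $\|S\|_1\le C_0\|F\|_1$. If $\varpi=1$ and $F\ge0$, one can take $\|S\|_1=\|F\|_1$. Moreover, $\mathcal P$ contains a nonzero null field.

Consequently, $\mathcal K_a$ increases with $a$ and contains every $R$ with $C_0[R]<a$.

*Proof for $\varpi=1$.* Let $F\ge0$, and put
$$\sigma(r,z)=\frac1r\int_r^\infty F_\theta(s,z)\,ds.$$
An equivariant test field has $\varphi_r(0,z)=0$. Fubini's theorem therefore gives
$$\int_0^\infty\sigma\,\partial_r\varphi_r\,r\,dr=\int_0^\infty F_\theta\frac{\varphi_r}{r}\,r\,dr,\qquad\int_0^\infty\sigma\,r\,dr=\int_0^\infty F_\theta\,r\,dr.$$
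So we may replace $F_\theta\,e_\theta\otimes e_\theta$ by $\sigma\,e_r\otimes e_r$ without changing the class or the norm. For general $F$, apply this to $F+|F|\,\mathrm{Id}$. Applying it to $\rho\,\mathrm{Id}$, with $\rho\ge0$ invariant, integrable and nonzero, gives a null element of $\mathcal P$.

*Proof for $\varpi=1+1/r$.* Let $\Psi=r^{-1/2}(1+r^2+\kappa^2z^2)^{-2}$, and consider the meridional field
$$Z_0=\begin{pmatrix}-r\Psi_r+r^2\Psi_{zz}&-r\Psi_z\\-r\Psi_z&\Psi+r^2\Psi_{zz}\end{pmatrix}.$$
Direct differentiation gives $\operatorname{div}Z_0=\nabla\big(r^2\Psi_{zz}-(r\Psi)_r\big)$. The boundary terms at the axis vanish, so $Z_0$ is null. Also
$$\tfrac12\Psi\le-r\Psi_r\le\tfrac92\Psi,\qquad r|\Psi_z|+r^2|\Psi_{zz}|\le C\kappa\Psi .$$
For small $\kappa>0$, $Z_0$ is therefore comparable to $\Psi\,\mathrm{Id}_2$, and $Z_0\in\mathcal P$.

Subtracting $F_\theta\,\mathrm{Id}$, we may assume that $F$ is meridional. For an equivariant $\varphi\in\mathcal V$, let $\Sigma$ be its planar symmetric gradient. Then
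$$\operatorname{tr}\Sigma=-\varphi_r/r,\qquad\Delta_y\varphi_r=\partial_r(\Sigma_{rr}-\Sigma_{zz})+2\partial_z\Sigma_{rz}.$$
Let $\varrho$ be a radial mollifier of radius $\delta<1/2$ centred at $y_*=(1,0)$. The equation $\Delta_y g=\delta_{y_*}-\varrho$ has a solution supported in the same disc, with $\int|\nabla g|\,dy\le C\delta$. Testing this equation with $\varphi_r$ gives
$$\operatorname{tr}\Sigma(y_*)+\int(J-r\varrho\,\mathrm{Id}_2):\Sigma\,dy=0,$$
where $J$ is a symmetric matrix field supported in the disc and $\int|J|\,dy\le C\delta$.

For large $M$, the field $Z=MrZ_0-r\varrho\,\mathrm{Id}_2$ is nonnegative, and $\delta_{y_*}\mathrm{Id}_2+Z+J$ annihilates every $\Sigma$. Push this measure forward by $(r,z)\mapsto(r_0r,r_0z+z_0)$. For each $y_0=(r_0,z_0)$ we obtain an annihilating measure $\delta_{y_0}\mathrm{Id}_2+Z_{y_0}+J_{y_0}$, with $Z_{y_0}\geq 0$ and
$$\int|Z_{y_0}|\varpi\,dy\le C_\delta\,\varpi(y_0),\qquad\int|J_{y_0}|\varpi\,dy\le C\delta\,\varpi(y_0).$$
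Integrate these measures against $r_0|F(y_0)|\,dy_0$ and add the result to $rF$. Since $F+|F|\,\mathrm{Id}_2\ge0$, this gives $F\sim S+F'$ with $S\in\mathcal P$, $F'$ meridional, and
$$\|S\|_1\le C_\delta\|F\|_1,\qquad \|F'\|_1\le C\delta\|F\|_1 .$$
Fix $\delta$ with $C\delta\le1/2$, iterate, and sum. ∎

The next lemma converts measure-valued stresses into integrable ones.

**Lemma 5.** Let $\varpi=1$, and put $\Lambda(\varphi)=\max_x\lambda_{\max}(\nabla^s\varphi(x))\ge0$.

(i) Suppose $f\in\mathcal H$ and $|\langle f,\varphi\rangle|\le a\|\nabla^s\varphi\|_\infty$ on $\mathcal V$. Then there is a unique $\mathcal If\in\mathcal Y$ with $\langle f,\varphi\rangle=\int\mathcal If:\nabla\varphi$ on $\mathcal V$, and $[\mathcal If]\le a$.

(ii) If $a>0$, $R\in\mathcal Y$ and $\int R:\nabla\varphi\le a\Lambda(\varphi)$ on $\mathcal V$, then $R\in\mathcal K_a$.

*Proof.* Suppose a finite measure $M$ is equivalent to an $L^1$ field $F$. For a radial mollifier $\varrho_\delta$ on $\mathbb R^3$,
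$$M\sim M*\varrho_\delta+(F-F*\varrho_\delta),\tag{1}$$
and the last term tends to $0$ in $L^1$.

(i) By Hahn–Banach, $\langle f,\varphi\rangle=\int\nabla\varphi:dM$ for a symmetric matrix measure of mass at most $a$. Hence $f+\operatorname{div}M=\nabla p$ for some distribution $p$. Measures belong to $W^{-1,5/4}_{\rm loc}$, and $\Delta p=\operatorname{div}\operatorname{div}M$. Elliptic regularity gives $p\in W_{\rm loc}^{-1,5/4}$.

For $\zeta\in C_c^\infty$, set
$$g=\operatorname{div}\big(\zeta(M-p\,\mathrm{Id})\big)=-\zeta f+(M-p\,\mathrm{Id})\nabla\zeta .$$
This is a compactly supported element of $W^{-1,5/4}$ that annihilates infinitesimal rigid motions. Korn's inequality on a large ball $\mathcal B$ gives $|g(\varphi)|\le C\|\nabla^s\varphi\|_{L^5(\mathcal B)}$. By duality, $\zeta M$ is equivalent to a symmetric field in $L^{5/4}(\mathcal B)\subset L^1$. By (1), it is also equivalent to an $L^1$ field whose norm exceeds the mass of $\zeta M$ by as little as we wish.

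Sum over a nonnegative partition of unity and average over $O(2)$. This gives $[\mathcal If]\le a$. Uniqueness holds by the definition of $\mathcal Y$.

(ii) Apply Hahn–Banach on $C_0(\mathbb R^3;\mathrm{Sym})$ with the sublinear functional $a\sup_x\lambda_{\max}$. We obtain a positive semidefinite measure $M\sim R$ of mass at most $a$, which we make equivariant by averaging. By (1), $M*\varrho_\delta\to R$ in $\mathcal Y$. By Lemma 4, $M*\varrho_\delta\in\mathcal K_a$. ∎

## 3. Convex integration with exact energy

A *Reynolds flow* on an open interval $I$ is a pair $u\in C(I;\mathcal H_\varpi)$, $R\in C(I;\mathcal Y)$ satisfying
$$\frac d{dt}\langle u,\varphi\rangle=\int(u\otimes u+R):\nabla\varphi\qquad(\varphi\in\mathcal V).$$

For a smooth meridional $Q$ with compact support in $\mathbb H$, let $\mathcal TQ=-\mathbb P\operatorname{div}Q$. Then $\langle\mathcal TQ,\varphi\rangle=\int Q:\nabla\varphi$ and $\operatorname{curl}\mathcal TQ=-\operatorname{curl}\operatorname{div}Q$. If $W(t)=\mathcal TQ(t)$, then $u+W$ is a Reynolds flow with stress
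$$R'=R+\partial_tQ-W\otimes W-u\otimes W-W\otimes u.\tag{2}$$

### 3.1 Bars and jets

Fix $0\le\alpha\in C_c^\infty(-1,1)$ with $\sum_{k\in\mathbb Z}\alpha(s-k)^2=1$, so that $\int\alpha^2=1$. Fix an even $\psi\in C_c^\infty(-1,1)$ with $\int(\psi'')^2=1$, and set $\eta_h(s)=h^{-1}\psi''(s/h)^2$.

Let $0<\varepsilon\le1$. Choose $y_0\in\mathbb H$, a unit vector $e\in\mathbb R^2$ and a length $\ell\le\varepsilon r_0/4$. Use orthonormal coordinates $(\xi_1,\xi_2)$ centred at $y_0$, with $\xi_1$ along $e$. Put
$$b(\xi_1)=\ell^{-1}\alpha(\xi_1/\ell)^2,\qquad B^0=r^{-1}b(\xi_1)\,\eta_{\varepsilon\ell}(\xi_2)\,e\otimes e.$$
We call $B=B^0/\|B^0\|_1$ an *$\varepsilon$-bar*. For $\varpi=1$ we have $B=B^0$.

For fixed $\varepsilon$, the averages $m^{-1}\sum_{j=1}^mB_j$ of $\varepsilon$-bars, with repetitions allowed, are dense in $\{S\in\mathcal P:\|S\|_1=1\}$. Indeed, their closure is convex. By approximation and diagonalization it suffices to treat $rS=\rho\,e\otimes e$ with $0\le\rho\in C_c(\mathbb H)$. Convolve $\rho$ with $b\,\eta_{\varepsilon\ell}$, take $\ell$ small, and approximate the convolution by Riemann sums.

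**Lemma 6.** Let $B$ be an $\varepsilon$-bar. For small $h>0$ there are smooth meridional fields $Q_h(s)$, $s\in\mathbb R$, supported in a fixed compact subset of $\mathbb H$, such that $W_h=\mathcal TQ_h$ satisfies, for all $s$,
$$[\partial_sQ_h-W_h\otimes W_h+B]+\big|\|W_h\|^2-1\big|\le C\varepsilon,\qquad N(W_h)\le C/\varepsilon.\tag{3}$$
Here $C$ is absolute. Moreover, $\sup_s\big(\|Q_h\|_1+\|W_h\|_{L^{3/2}}\big)\to0$ as $h\to0$.

*Proof.* First let $\varpi=1$. On the square $|\xi_i|\le\ell$ we have $|r/r_0-1|\le\varepsilon/2$. Set
$$L=h/\varepsilon^2,\qquad c=(h\sqrt{r_0})^{-1},$$
with $h$ so small that $L\le\ell/2$. Define
$$f(\sigma)=L^{-1/2}\sum_k\alpha\Big(\frac{\sigma-k\ell}L\Big),\qquad A=\alpha(\xi_1/\ell)f(\xi_1-cs),\qquad\Xi=A\,h^{3/2}\psi(\xi_2/h).$$
Then $\int A^2d\xi_1=\int_0^\ell f^2=1$ for every $s$. The support of $\Xi(s)$ has area at most $CLh$, so
$$\|\partial_s^k\partial_1^i\partial_2^j\Xi\|_{L^p(dy)}\le C(c/L)^kL^{-i}h^{2-j}(Lh)^{1/p-1/2}.\tag{4}$$

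*The jet.* In the $\xi$-frame put
$$Q^1=-\frac{\sqrt{r_0}}r\begin{pmatrix}0&\partial_2\Xi\\\partial_2\Xi&-2\partial_1\Xi\end{pmatrix},\qquad w=-\operatorname{div}Q^1=\frac{\sqrt{r_0}}r\big(\partial_2^2\Xi,\,-\partial_1\partial_2\Xi\big).$$
Since $\operatorname{div}_y(rw)=0$, we have $w=\mathcal TQ^1$. From (4) and $(\partial_2^2\Xi)^2=A^2\eta_h$ we get
$$\|\partial_sQ^1\|_1\le C\sqrt{r_0}\,ch\sqrt{h/L}=C\varepsilon,\qquad N(w)\le C\sqrt{L/h}=C/\varepsilon,$$
and
$$\|w\otimes w-r^{-1}A^2\eta_h\,e\otimes e\|_1\le C\varepsilon.\tag{5}$$

*The corrector.* Let $\Phi(\sigma)=\int_0^\sigma(f^2-1/\ell)$. This function is $\ell$-periodic and $|\Phi|\le1$. Put
$$q=-c^{-1}\alpha(\xi_1/\ell)^2\,\Phi(\xi_1-cs)\,\eta_h(\xi_2),\qquad Q^2=r^{-1}q\,e\otimes e.$$
Then
$$\partial_sq=(A^2-b)\eta_h,\qquad\|\partial_1\partial_2^jq\|_{L^p(dy)}\le Cc^{-1}h^{-j}(Lh)^{1/p-1}.$$
Hence $v=\mathcal TQ^2=-\mathbb P(r^{-1}\partial_1q\,e)$ satisfies
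$$\|v\|\le Cr_0^{-1/2}c^{-1}(Lh)^{-1/2}=C\varepsilon,\qquad N(v)\le Cr_0^{-1/2}(ch)^{-1}=C.$$

Take $Q_h=Q^1+Q^2$, so that $W_h=w+v$. Then (5) also holds for $W_h$. This proves the energy estimate in (3), and it gives
$$\|\partial_sQ_h-W_h\otimes W_h+r^{-1}b\,\eta_h\,e\otimes e\|_1\le C\varepsilon.$$

*Changing the width.* The function $\eta_{\varepsilon\ell}-\eta_h$ is even and has mean zero. It therefore equals $\Theta''$, where $\Theta$ is supported in $[-\varepsilon\ell,\varepsilon\ell]$ and $|\Theta'|\le1$. The field
$$\frac1r\begin{pmatrix}b\Theta''&-b'\Theta'\\-b'\Theta'&b''\Theta\end{pmatrix}$$
is divergence free, and all its entries except the first have norm at most $C\varepsilon$. Thus $[B-r^{-1}b\,\eta_h\,e\otimes e]\le C\varepsilon$, which completes (3).

For a fixed bar, the same bounds give $\|Q_h\|_1=O(h)$ and $\|W_h\|_{L^{3/2}}=O(h^{1/3})$.

For $\varpi=1+1/r$, use $\lambda Q_h(\lambda s)$ with $\lambda^{-2}=\|B^0\|_1$. On the square, $\lambda^2\varpi=1+O(\varepsilon)$. The only nonlocal estimate in (3) is the one for $\|v\|$, and it follows from the boundedness of $\mathbb P$ on $L^2(\varpi)$. ∎

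### 3.2 One step

**Proposition 7.** There is an absolute constant $K\ge1$ with the following property. Let $(u,R)$ be a Reynolds flow on $I$. Let $a,\beta,\varepsilon$ be positive continuous functions on $I$, with $\varepsilon\le1$ and $R(t)\in\mathcal K_{a(t)}$. Then there is a Reynolds flow $(u+W,R')$ such that, at every time,
$$[R']+\big|\|u+W\|^2-\|u\|^2-a\big|\le K\varepsilon a,$$
$$\|W\|+\varepsilon N(W)\le K\sqrt a,\qquad|\langle W,\varphi\rangle|\le\beta\|\nabla^s\varphi\|_\infty\quad(\varphi\in\mathcal V).$$

*Proof.* We describe two operations on a Reynolds flow. Each involves a cutoff $0\le\chi\in C_c^\infty(I)$ and changes nothing outside its support. Below, $o(1)$ denotes an error that can be made arbitrarily small, uniformly in time. In both operations $\|Q\|_1=o(1)$.

*Operation A: removing one bar.* Given an $\varepsilon'$-bar $B$, use (2) with
$$Q(t)=\chi(t)\,Q_h\Big(\int^t\chi\Big).$$
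Then $\partial_tQ=\chi^2\partial_sQ_h+o(1)$ as $h\to0$.

The fields $W$ are bounded in $L^2(\varpi)$ and tend to zero in $L^{3/2}$. The set $u(\operatorname{supp}\chi)$ is compact in $L^2(\varpi)$. Approximating it by finitely many bounded fields with compact support off the axis gives $\int|u||W|\varpi=o(1)$.

By Lemma 6, the stress changes by $-\chi^2B$ and $\|u\|^2$ changes by $\chi^2$, both up to errors of size $C\varepsilon'\chi^2+o(1)$. Also $\|W\|+\varepsilon'N(W)\le C\chi$.

*Operation B: separating bars in time.* Let $\bar B=m^{-1}\sum_{j=1}^mB_j$ with $m\ge2$, and set $g_j(s)=\sum_k\alpha(s-j-km)$. Then $\sum_jg_j^2=1$, and at most two of the $g_j$ are nonzero at any point. The function $g_j^2-1/m$ has a periodic primitive $G_j$. Put
$$\chi_j(t)=\chi(t)g_j(\mu t),\qquad Q=\mu^{-1}\chi^2\sum_jG_j(\mu t)B_j.$$
As $\mu\to\infty$ we have $\|W\|+N(W)=o(1)$, and the stress changes by $\sum_j\chi_j^2B_j-\chi^2\bar B+o(1)$.

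*Assembly.* Each $t_0\in I$ has a neighbourhood on which, for some average $\bar B$ of $\varepsilon(t_0)$-bars,
$$[R(t)-a(t_0)\bar B]+|a(t)-a(t_0)|\le\varepsilon(t)a(t),\qquad\tfrac12\le\varepsilon(t)/\varepsilon(t_0)\le2.$$
Choose a locally finite smooth partition $\sum_i\vartheta_i^2=1$ subordinate to these neighbourhoods, with $\vartheta_i\ge0$ compactly supported and at most two nonzero at any time. Let $t_i$ and $\bar B_i$ be the associated times and averages, and put $\chi_i=\sqrt{a(t_i)}\,\vartheta_i$. Then
$$\Big[R-\sum_i\chi_i^2\bar B_i\Big]+\Big|a-\sum_i\chi_i^2\Big|\le\varepsilon a.$$

For each $i$ in turn, apply Operation B to $(\chi_i,\bar B_i)$. Then apply Operation A successively to the resulting pairs $(\chi_{ij},B_{ij})$. Each operation acts on the flow produced by the preceding ones, so all cross terms are accounted for. In the $k$-th operation, make every $o(1)$ smaller than
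$$2^{-k}\min_{\operatorname{supp}\chi_i}\min(\varepsilon a,\sqrt a,\beta).$$

Only finitely many operations affect a given compact time interval. At each time at most four $\chi_{ij}$ are nonzero, and $\sum\chi_{ij}^2=\sum\chi_i^2\le2a$. Hence $\sum\chi_{ij}\le C\sqrt a$. Summing the estimates proves the proposition. ∎

### 3.3 Iteration

**Proposition 8.** Let $(u,R)$ be a Reynolds flow on $I$. Let $D,\gamma,\beta$ be positive continuous functions with $\gamma<D$ and $R(t)\in\mathcal K_{D(t)-\gamma(t)}$. Then there is $W\in C(I;\mathcal H_\varpi)$ such that $u+W$ solves Euler on $I$ and
$$\|u+W\|^2=\|u\|^2+D,\qquad\|W\|\le C\sqrt D,\qquad N(W)\le C\frac{D^{3/2}}\gamma,\tag{6}$$
$$|\langle W,\varphi\rangle|\le\beta\|\nabla^s\varphi\|_\infty\qquad(\varphi\in\mathcal V).\tag{7}$$

*Proof.* Let $\varepsilon_0=1/(10KC_0)$. We construct flows $(u_k,R_k)$, using $2^{-k}\beta$ at step $k$. Write $d_k=\|u\|^2+D-\|u_k\|^2$.

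First apply Proposition 7 with $a=D-\gamma$ and $\varepsilon=\varepsilon_0\gamma/D$. This gives $C_0[R_1]\le\gamma/10$ and $|d_1-\gamma|\le\gamma/10$. The increment obeys the two inequalities in (6).

Suppose now that $d_k>0$ and $C_0[R_k]<d_k/2$, as holds for $k=1$. By Lemma 4, $R_k\in\mathcal K_{d_k/2}$. Apply Proposition 7 with $a=d_k/2$ and $\varepsilon=\varepsilon_0$. Then
$$C_0[R_{k+1}]\le d_k/20,\qquad|d_{k+1}-d_k/2|\le d_k/20,$$
$$\|u_{k+1}-u_k\|+N(u_{k+1}-u_k)\le C\sqrt{d_k}.$$
So the induction continues, and $d_k$ decays geometrically. These later increments sum to at most $C\sqrt\gamma$ in both norms. The sequence $u_k$ converges locally uniformly in $\mathcal H_\varpi$, and $[R_k]\to0$ locally uniformly. The limit has all the stated properties. ∎

## 4. Vanishing viscosity and the proof of Theorem 1

In this section $\varpi=1$ and $E=\|u_0\|^2$. We may assume $E>0$. For $\varphi\in\mathcal V$, set
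$$\Pi_\varphi(v)=\Lambda(\varphi)\|v\|^2-\int v\otimes v:\nabla\varphi .$$
This is a bounded nonnegative quadratic form on $\mathcal H$. It is therefore convex and weakly lower semicontinuous.

Let $\mathcal E$ be a bounded Borel function of time. A weakly continuous $v:[0,\infty)\to\mathcal H$ is *$\mathcal E$-dissipative* if $\|v(t)\|^2\le\mathcal E(t)$ for all $t$ and
$$\langle v(t)-v(s),\varphi\rangle\le\int_s^t\big(\Lambda(\varphi)\mathcal E-\Pi_\varphi(v)\big)\qquad(\varphi\in\mathcal V,\ s<t).\tag{8}$$
This condition is jointly convex in $(v,\mathcal E)$. It is preserved by increasing $\mathcal E$ and by concatenation in time. On an interval where $\|v\|^2=\mathcal E$, applying (8) to $\pm\varphi$ shows that $v$ solves Euler.

Let $\mathcal D(u_0)$ be the set of $E$-dissipative $v$ with $v(0)=u_0$ and
$$(\operatorname{curl}v(t))^\pm(\mathbb H)\le\omega_0^\pm(\mathbb H)\qquad(t\ge0).\tag{9}$$
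We use weak $L^2$ convergence, locally uniformly in time.

**Lemma 9.** The set $\mathcal D(u_0)$ is convex and sequentially compact. Every sequence $u^{\nu,\delta}$ with $(\nu,\delta)\to0$ has a subsequence converging to an element of $\mathcal D(u_0)$. In particular, $\mathcal D(u_0)$ is nonempty.

*Proof.* Condition (9) defines a closed convex subset of $\mathcal H$. By (8),
$$|\langle v(t)-v(s),\varphi\rangle|\le E\,\|\nabla^s\varphi\|_\infty|t-s|.\tag{10}$$
Compactness follows from Arzelà–Ascoli, lower semicontinuity of $\Pi_\varphi$ and Fatou's lemma.

Swirl-free axisymmetric data lying in all $H^k$ generate global smooth Navier–Stokes solutions that satisfy the energy equality [13]. The function $\Omega=\omega/r$ solves
$$\partial_t\Omega+u\cdot\nabla\Omega=\nu\Big(\Delta+\frac2r\partial_r\Big)\Omega .$$
As a linear equation, this preserves positivity and does not increase the integral of a nonnegative solution. Indeed, the only contribution to $\frac d{dt}\int\Omega\,r\,dy$ is $-2\nu\int\Omega(0,z)\,dz\le0$. See [1, Proposition 2.4] for the cylinder and [9, 10] for $\mathbb R^3$. The heat flow has the same two properties, also for measure data [10].

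Apply this separately to the positive and negative parts of the initial vorticity. It follows that $u^{\nu,\delta}$ satisfies (9). Moreover, $\|u^{\nu,\delta}\|^2\le E$ and
$$\frac d{dt}\langle u^{\nu,\delta},\varphi\rangle\le\Lambda(\varphi)E-\Pi_\varphi(u^{\nu,\delta})+\nu\langle u^{\nu,\delta},\Delta\varphi\rangle.$$
The same compactness argument now applies. ∎

*Proof of Theorem 1.* Write $\mathcal D=\mathcal D(u_0)$. For $n\ge1$ define
$$T_n=\inf\{t:\ \|v(t)\|^2\le(1-2^{-n})E\text{ for some }v\in\mathcal D\},\qquad T_*=\inf_nT_n,$$
with $\inf\emptyset=\infty$. The sequence $T_n$ is nonincreasing. By compactness and weak lower semicontinuity of the norm, each finite $T_n$ is attained.

**Step 1: before $T_*$.** For $t<T_*$, every $v\in\mathcal D$ has $\|v(t)\|^2=E$. Since $\mathcal D$ is convex and the Hilbert norm is strictly convex, all elements of $\mathcal D$ coincide on $[0,T_*)$. Their common value $v$ solves Euler there and is strongly continuous.

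By Lemma 9, the whole family $u^{\nu,\delta}$ converges weakly to $v$, uniformly on $[0,T]$ for $T<T_*$. Since $v([0,T])$ is compact,
$$\|u^{\nu,\delta}-v\|^2\le2E-2\langle u^{\nu,\delta},v\rangle\to0$$
uniformly on $[0,T]$. This proves the theorem if $T_*=\infty$. From now on assume $T_*<\infty$, and put $I=(T_*,\infty)$.

**Step 2: restarting and averaging.** If $T_n<\infty$, follow an element $v\in\mathcal D$ that attains $T_n$ up to that time. The field $v(T_n)$ is again a vortex-sheet datum, so we can continue with a time translate of an element of $\mathcal D(v(T_n))$. This gives $v_n\in\mathcal D$ that is $\mathcal E_n$-dissipative, with
$$\mathcal E_n=E-2^{-n}E\,\mathbf 1_{\{t\ge T_n\}}.$$
If $T_n=\infty$, take any $v_n\in\mathcal D$.

Let $\theta_n=1/(n(n+1))$, so that $\sum\theta_n=1$. Then $\bar v=\sum_n\theta_nv_n$ belongs to $\mathcal D$ and is $(E-\Gamma)$-dissipative, where
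$$\Gamma(t)=E\sum_{n:\,T_n\le t}\theta_n2^{-n}.$$
The function $\Gamma$ is nondecreasing, vanishes for $t<T_*$, and is positive on $I$.

**Step 3: smoothing in time.** Define $\tau\in C^1$ by $\tau(0)=0$ and $\tau'(t)=(2E)^{-1}\int_{t-1}^t\Gamma$. Then $\tau=0$ on $[0,T_*]$, $\tau>0$ on $I$, and $0\le\tau'\le\Gamma/(2E)$. Fix a probability density $\kappa\in C_c^\infty(0,1)$ and set
$$\bar u(t)=\int_0^1\bar v\big(t+\lambda\tau(t)\big)\kappa(\lambda)\,d\lambda .$$

For $0\le\lambda\le1$ we have $1+\lambda\tau'\ge1$ and
$$(1+\lambda\tau')\big(E-\Gamma(t+\lambda\tau)\big)\le E-\Gamma(t)/2.$$
Since $\Pi_\varphi\ge0$, a change of variables in (8) shows that each $\bar v(t+\lambda\tau(t))$ is $(E-\Gamma/2)$-dissipative. By convexity, so is $\bar u$. In particular, **$\bar u$ belongs to $\mathcal D$**. Moreover, $\bar u\in C^1(I;\mathcal H)$, and
$$D:=E-\|\bar u\|^2\ge\Gamma.$$

For $t\in I$,
$$\langle\partial_t\bar u(t),\varphi\rangle=\int k(t,s)\frac d{ds}\langle\bar v(s),\varphi\rangle\,ds,$$
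where $k(t,s)=\tau(t)^{-1}(1+\lambda\tau'(t))\kappa(\lambda)$ and $\lambda=(s-t)/\tau(t)$. The map $t\mapsto k(t,\cdot)$ is continuous into $L^1$. By (10) and Lemma 5(i), applied also to differences, $\mathcal I\partial_t\bar u\in C(I;\mathcal Y)$. Thus $\bar u$ is a Reynolds flow on $I$ with stress
$$R=\mathcal I\partial_t\bar u-\bar u\otimes\bar u.$$

Differentiating (8) from the right gives $\int R:\nabla\varphi\le(D-\Gamma/2)\Lambda(\varphi)$. By Lemma 5(ii),
$$R(t)\in\mathcal K_{D(t)-\Gamma(t)/2}.\tag{11}$$

**Step 4: the gap controls the deficit.** Fix $t\in I$, and let $n$ be the least index with $T_n\le t$. Then $\Gamma(t)\ge\theta_n2^{-n}E$. We also have $D(t)\le2^{1-n}E$. This is trivial for $n=1$. For $n>1$ it follows from $\bar u\in\mathcal D$ and $t<T_{n-1}$.

The sequence $n(n+1)2^{-n/4}$ is bounded. Hence there is an absolute $c_1>0$ such that
$$\gamma:=c_1D^{5/4}E^{-1/4}\le\Gamma/2\qquad\text{on }I.\tag{12}$$

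**Step 5: conclusion.** By (11) and (12), Proposition 8 applies to $(\bar u,R)$ with these $D$ and $\gamma$. Take $\beta(t)=\beta_0(t-T_*)$, where $\beta_0>0$. Define $u=\bar u$ on $[0,T_*]$ and $u=\bar u+W$ on $I$.

By (7), $u$ is weakly continuous at $T_*$. It solves Euler on both sides of $T_*$, so it is a global weak solution. By (6), $\|u\|^2=E$ on $I$. Together with Step 1, this proves (a) and (c).

For (b), take $\bar\omega=\operatorname{curl}\bar u$, which satisfies (9). Take $\tilde\omega=\operatorname{curl}W$ on $I$ and $\tilde\omega=0$ on $[0,T_*]$. Then
$$N(W)\le CD^{3/2}/\gamma\le C(DE)^{1/4}\le C\sqrt E .$$
If $T_*=0$, weak continuity of $\bar u$ gives $D(t)\to0$, and hence $N(W(t))\to0$, as $t\to0$.

Finally, fix $t_1\in I$. We have $W(t_1)\ne0$ because $D(t_1)>0$. On the other hand, (7) gives $W(t_1)\rightharpoonup0$ as $\beta_0\to0$. So the construction yields infinitely many distinct solutions. ∎

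## 5. Proofs of Theorems 2 and 3

*Proof of Theorem 2.* Take $\varpi=1+1/r$. Then $N(W)\ge\int_{\mathbb H}|\operatorname{curl}W|\,dy$. As in [15], we connect the datum to a smooth Euler flow through a flow with small stress.

By the Biot–Savart law, $u_0$ is smooth off a compact set disjoint from the axis, and $|\nabla^ju_0|=O(|x|^{-3-j})$ at infinity. Hence $u_0\in\mathcal H_\varpi$. Also, $u_0$ is the sum of a field in $L^1(\varpi)$ and a field with gradient in $L^1(\varpi)$. Since $\varpi\in A_1$, it follows that
$$e^{\sigma\Delta}u_0\to u_0\ \text{ in }\mathcal H_\varpi\ \ (\sigma\to0),\qquad\|\nabla^se^{\sigma\Delta}u_0\|_1\le C(u_0)\,\sigma^{-1/2}\ \ (\sigma\le1).$$

Choose meridional $M_k\in C_c^\infty(\mathbb H)$ with $M_k\to u_0\otimes u_0$ in $\mathcal X$. Choose $t_k\downarrow0$, with $t_1\le1$, so that
$$t_k\sum_{j\le k+1}\big(\|\mathcal TM_j\|+\|\mathcal TM_j\|_{H^k}+N(\mathcal TM_j)\big)\le2^{-k}.$$
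Let $M(t)$ be piecewise linear with $M(t_k)=M_k$, and put $V(t)=\int_0^t\mathcal TM$. Then $V(t)$ lies in every $H^k$, and $\|V(t)\|+N(V(t))\to0$ as $t\to0$.

The field $v(t)=e^{t^4\Delta}u_0+V(t)$ is a Reynolds flow on $(0,t_1)$ with stress
$$R_v=M-8t^3\nabla^se^{t^4\Delta}u_0-v\otimes v.$$
As $t\to0$, $v\to u_0$ in $\mathcal H_\varpi$ and $R_v\to0$ in $\mathcal X$. The positive and negative parts of $\operatorname{curl}v(t)$ have mass at most $\omega_0^\pm(\mathbb H)+N(V(t))$.

Fix a small $t_0>0$. Swirl-free axisymmetric $H^3$ data generate global Euler solutions that are continuous in $H^3$ [17]. Let $U$ be the one with $U(t_0)=v(t_0)$. It conserves energy and transports $\omega/r$, so it conserves $\int\omega^\pm dy$. It is continuous in $\mathcal H_\varpi$ because $H^1\subset L^2(\varpi)$.

Let $\chi$ increase smoothly from $0$ to $1$ on $[t_0,t_0+\delta]$, with $\chi'\le2/\delta$. Put $\bar u=(1-\chi)v+\chi U$. Its stress $R$ equals $R_v$ before $t_0$ and vanishes after $t_0+\delta$. In between,
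$$R=(1-\chi)(v\otimes v+R_v)+\chi\,U\otimes U-\bar u\otimes\bar u+\chi'\int_{t_0}^t(U\otimes U-v\otimes v-R_v).$$
This has norm at most $3\|R_v(t_0)\|_1+o(1)$ as $\delta\to0$.

Choosing $t_0$ and then $\delta$ small, we make $\sup_t[R]$ as small as we wish, and $\bar u$ satisfies the bounds of the theorem with $\eta/2$. Choose a uniformly small continuous function $D>2C_0[R]$ with $D(t)\to0$ as $t\to0$. By Lemma 4, Proposition 8 applies on $(0,\infty)$ with $\gamma=D/2$ and $\beta=1$. It gives a solution $\bar u+W$ with $\|W\|+N(W)\le C\sqrt D$. This solution attains $u_0$ strongly and satisfies the required bounds. ∎

*Proof of Theorem 3.* In Sections 2–4, replace $\mathbb R^3$ and $\mathbb H$ by $\mathbb R^2$ with Lebesgue measure. Replace the factors $r$, $r_0$ and $\varpi$ by $1$, and drop equivariance.

Lemma 4 is then immediate, with $S=F+|F|\,\mathrm{Id}_2$ in general and $S=F$ when $F\ge0$. In Lemma 9, global smoothness is classical, and (9) follows from $\partial_t\omega+u\cdot\nabla\omega=\nu\Delta\omega$. Lemmas 5 and 6, Propositions 7 and 8, and Steps 1–5 are unchanged. ∎
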